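\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\seq}{\subseteq}
\newcommand{\bbar}{\bar{b}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\vc}{vc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[VC-density in dp-minimal theories]{Generic stability, packing numbers, and VC-density in dp-minimal theories}
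\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the VC-density problem for dp-minimal theories. Specifically, we prove the following.
\begin{enumerate}
\item In a dp-minimal theory, a formula in $m$ variables has at most $n^{m+o(1)}$ types over any $n$ parameters. This gives the optimal VC-density function for all VC-minimal theories and for the $p$-adic fields.
\item A theory is dp-minimal if and only if each definable family with $m$ parameter variables has $\epsilon$-packing number at most $\epsilon^{-m-o(1)}$, uniformly over all Keisler measures.
\item In a dp-minimal theory, an indiscernible sequence is a Morley sequence in a generically stable $1$-type as soon as its first two terms are.
\end{enumerate}
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{CGH}, Conant, Gannon, and Hanson study two aspects of tameness for Keisler measures. One is generic stability, where their main questions have since been answered \cite{CGH2}. The other is the size of $\epsilon$-separated families. They show that a formula is NIP exactly when its packing numbers are finite for every measure. In this paper we use generic stability to find the growth rate of these numbers in dp-minimal theories.

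By Haussler's packing lemma, this growth rate is governed by VC-density. Let $T$ be a complete one-sorted theory with infinite models. Given a formula $\varphi(x,y)$, let $\pi_\varphi(n)$ be the largest number of $\varphi$-types, in the variables $x$, over a set of $n$ parameters. Define
\[
\vc^T(m)=\sup_{\varphi(x,y),\ |x|=m}\ \inf\{r>0:\pi_\varphi(n)=O(n^r)\}.
\]
The formula $\bigvee_{i\leq m}x_i=y$ shows that $\vc^T(m)\geq m$. Aschenbrenner, Dolich, Haskell, Macpherson, and Starchenko \cite{ADHMS} began the systematic study of this function. It is easy to see that $\vc^T(1)=1$ implies dp-minimality \cite{DGL}. The converse, and the passage from one variable to several, are the subject of a well-known problem (see \cite{ADHMS,KOU,GH}).
\begin{quotation}
If $T$ is dp-minimal, must $\vc^T(m)=m$ for all $m$?
\end{quotation}

Positive answers have been obtained for particular classes of theories. These include weakly o-minimal theories \cite{ADHMS}, algebraically closed valued fields (Basu and Patel \cite{BP}, using Berkovich spaces), and nowhere dense graphs \cite{PST}. Guingona \cite{Gui} settled the case $m=2$ for VC-minimal theories, and \cite{ADHMS} gives the bound $2m-1$ for $\mathbb{Q}_p$. Almost linear bounds in one variable also appear in structural graph theory (e.g., \cite{DEMMPT}). For general dp-minimal theories, Kaplan, Onshuus, and Usvyatsov \cite{KOU} proved that $m$-tuples have dp-rank at most $m$, and Guingona and Hill \cite{GH} obtained the expected count when the parameters form an indiscernible sequence. The difficulty is that an arbitrary finite set need not have an indiscernible part large enough to reflect the number of types over it. To our knowledge, even finiteness of $\vc^T(1)$ was open.

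We answer the question positively. Following \cite{CGH}, let $\#(\varphi,\mu,\epsilon)$ be the supremum of the sizes of finite families of instances $\varphi(x,b)$ whose pairwise symmetric differences have $\mu$-measure at least $\epsilon$.

\begin{maintheorem}
The following are equivalent.
\begin{enumerate}[$(i)$]
\item $T$ is dp-minimal.
\item $\vc^T(m)=m$ for all $m\geq 1$.
\item $\vc^T(1)<2$.
\item For any formula $\varphi(x,y)$ and $\eta>0$, there is some $K$ such that $\#(\varphi,\mu,\epsilon)\leq K\epsilon^{-|y|-\eta}$ for all Keisler measures $\mu$ in $x$ and all $0<\epsilon<1$.
\end{enumerate}
\end{maintheorem}

The new implication is $(i)\Rightarrow(ii)$. Its proof takes place in an ultrapower, where finite sets are measured by coarse pseudofinite dimension. It has three parts.
\begin{enumerate}[$(1)$]
\item A formula in $m$ variables with too many types yields more than $m$ ``thin'' definable sets with a common point (Section \ref{sec:density}).

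If the parameters of these sets were independent, this would contradict \cite{KOU}. We cannot make them independent. However, we can make them \emph{expanding}, which means that repeatedly resampling one parameter at a time loses information at an exponential rate.

\item For an expanding tuple, no single element can be tied by formulas of $T$ to every subtuple that omits one entry (Theorem \ref{thm:unlinked}).

A counterexample would give a generically stable type (Section \ref{sec:counting}), along with a random walk on its realizations. By a rigidity property of such types (Section \ref{sec:gs}), consecutive steps of the walk are dependent. We show that this is incompatible with the loss of information.

\item Using $(2)$, we eliminate one variable at the cost of one thin set, and conclude by induction (Theorem \ref{thm:thin}).
\end{enumerate}

Several ideas are borrowed. The induction in $(3)$ is modeled on subadditivity of dp-rank \cite{KOU}. Expansion is a version of approximate tensorization of entropy \cite{CMT}, and we obtain it as one obtains expanding subgraphs in extremal graph theory (e.g., \cite{Tom}). One step in $(2)$ is a form of dependent random choice \cite{FS}. Part $(1)$ combines order shattering \cite{ARS} with the matchings of Chazelle and Welzl \cite{CW}. We do not settle the corresponding problem for theories of higher dp-rank (see Question \ref{ques:rank}).

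\section{Preliminaries}

Let $T$ be a complete $\cL$-theory as above, with monster model $\cU$. The letters $x$, $y$, $z$ denote finite tuples of variables.

\subsection{Dp-minimality and generically stable types}

The theory $T$ is \textbf{dp-minimal} if, whenever two infinite sequences of tuples are mutually indiscernible over a small set $A$ and $c\in\cU$ is a single element, one of the sequences is indiscernible over $Ac$. Equivalently, there is no ict-pattern of depth two in one variable. Dp-minimal theories are NIP, and their reducts are dp-minimal. See \cite[Chapter 4]{Sim}.

We use $P$ and $Q$ for global $\cL$-types. An $M_0$-invariant type $P$ is \textbf{generically stable over $M_0\prec\cU$} if $\lim_i\tp(a_i/\cU)=P$ for every Morley sequence $(a_i)_{i<\omega}$ in $P$ over $M_0$. For $A\supseteq M_0$, we have $(a,b)\models (P\otimes Q)|_A$ when $b\models Q|_A$ and $a\models P|_{Ab}$.

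\begin{fact}[{\cite[Section 3]{HP}, \cite[Section 2.2.2]{Sim}}]\label{fact:gs}
Assume $T$ is NIP.
\begin{enumerate}[$(a)$]
\item A global type that is definable over $M_0$ and finitely satisfiable in $M_0$ is generically stable over $M_0$.
\item If $P$ and $Q$ are generically stable over $M_0$, then they commute and $P\otimes Q$ is generically stable over $M_0$. In particular, each power $P^{(k)}$ is generically stable and symmetric in its variables.
\end{enumerate}
\end{fact}

\subsection{Set systems}

We need three standard results. Part $(a)$ below is the Vapnik-Chervonenkis theorem (see \cite[Chapter 6]{Sim}). Part $(b)$ is Haussler's packing lemma \cite{Hau}, in the form of \cite[Lemma 5.14]{Mat}. Part $(c)$ is due to Chazelle and Welzl \cite{CW} (see \cite[Theorem 5.17]{Mat}).

\begin{fact}\label{fact:VC}
Let $\cS$ be a family of subsets of a set $\Omega$, with finite VC-dimension.
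\begin{enumerate}[$(a)$]
\item There is some $s$ such that every nonempty finite $X\seq\Omega$ contains points $a_1,\ldots,a_s$ (possibly repeated) satisfying, for all $S\in\cS$,
\[
\left|\frac{|S\cap X|}{|X|}-\frac{|\{i:a_i\in S\}|}{s}\right|<\frac13.
\]
\item Suppose $r>1$ and $\cS$ cuts out $O(n^r)$ subsets from any $n$-element set. (Such an $r$ exists by the Sauer-Shelah Lemma.) Then $\epsilon$-separated subfamilies of $\cS$ have size $O(\epsilon^{-r})$, uniformly over all finitely additive probability measures.
\item There are $K$ and $0<\alpha<1$ such that every finite $U\seq\Omega$ can be split into pairs, with at most one point left over, so that each $S\in\cS$ separates at most $K|U|^\alpha$ of the pairs.
\end{enumerate}
\end{fact}

\subsection{Coarse dimension}\label{sec:coarse}

Assume $\cL$ is countable and fix $M\models T$. Let $V$ consist of the hereditarily finite sets over $M\sqcup\R$. We equip $V$ with membership, the $\cL$-structure on $M$, the ordered field structure on $\R$, the cardinality function, and Skolem functions, all in a countable language. Let $V^*$ be a nonprincipal ultrapower of $V$ indexed by $\omega$. Then $V^*$ is $\aleph_1$-saturated. It contains an ultrapower $M^*$ of $M$, which we view as an elementary substructure of $\cU$. Sets belonging to $V^*$ are called \emph{hyperfinite}.

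Fix a nonstandard positive integer $\mathbf{n}\in V^*$. A \textbf{base} is a countable subset of $V^*$ containing $\mathbf{n}$. The notation $\tp^+$, $\equiv^+$, and $\dcl$ refers to the full structure $V^*$, as do definability and algebraicity over a base. Given a base $C$, set $M_C=\dcl(C)\cap M^*$. Then $M_C\prec M^*$ because of the Skolem functions.

For a hyperfinite set $X$, let $\delta(X)$ be the standard part of $\log|X|/\log\mathbf{n}$. Other definable sets have dimension $\infty$. The dimension of a partial type is the infimum of the dimensions of its finite conjunctions, and $\delta(a/C)=\delta(\tp^+(a/C))$. Note that $|X|\leq\mathbf{n}^{\alpha}$ is a first-order condition for rational $\alpha$. Thus $\delta$ is continuous in the sense of \cite{Hru}, and we have the following.

\begin{fact}[{\cite[Section 2]{Hru}, \cite[Section 2]{BB}}]\label{fact:delta}
Let $C$ be a base.
\begin{enumerate}[$(a)$]
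\item \textnormal{(Invariance)} $\delta(a/Cb)$ depends only on $\tp^+(ab/C)$.
\item \textnormal{(Additivity)} $\delta(ab/C)=\delta(a/Cb)+\delta(b/C)$.
\item \textnormal{(Extension)} Any consistent partial type $\Sigma$ over $C$ has a realization $a$ with $\delta(a/C)=\delta(\Sigma)$.
\end{enumerate}
\end{fact}

When $\delta(a/C)<\infty$ and $E$ is countable, define
\[
I(a;E/C)=\delta(a/C)-\delta(a/CE).
\]
We say that $a$ is \textbf{independent} from $E$ over $C$ if this is $0$. We will freely use the following consequences of additivity for tuples of finite dimension.
\begin{enumerate}[\hspace{5pt}$\ast$]
\item $I(a;b/C)=I(b;a/C)\leq\delta(b/C)$.
\item $I(ab;E/C)=I(b;E/C)+I(a;E/Cb)$.
\item If $\delta(a'/Ca)=0$, for instance if $a'$ is algebraic over $Ca$, then $I(a';E/C)\leq I(a;E/C)$.
\item Adding elements of dimension $0$ to the base changes no dimensions.
\end{enumerate}

\begin{lemma}\label{lem:indisc}
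If $\delta(a/C)<\infty$, then there is a sequence $(a_k)_{k<\omega}$ of realizations of $\tp^+(a/C)$ that is $C$-indiscernible in $V^*$ and satisfies $\delta(a_1/Ca_0)=\delta(a/C)$.
\end{lemma}
\begin{proof}
By extension, choose a sequence of realizations in which each term is independent from its predecessors. Fix a formula $\chi(u,v)$ of $V^*$ over $C$ and a rational $\alpha<\delta(a/C)$. Every increasing pair $(u,v)$ from this sequence satisfies the first-order condition ``if $|\chi(u,V^*)|\leq\mathbf{n}^\alpha$ then $\neg\chi(u,v)$''. So any indiscernible sequence realizing its EM-type over $C$ is as required.
\end{proof}

\section{Generically stable types in dp-minimal theories}\label{sec:gs}

In Sections \ref{sec:gs} through \ref{sec:expanding}, we assume $T$ is dp-minimal. The main result of this section is the following.

\begin{theorem}\label{thm:pairs}
Let $P$ be a type in one variable that is generically stable over $M_0$. If $(a_i)_{i<\omega}$ is $M_0$-indiscernible and $(a_0,a_1)\models P^{(2)}|_{M_0}$, then $(a_i)_{i<\omega}$ is a Morley sequence in $P$ over $M_0$.
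\end{theorem}

We first need two lemmas, in which $A$ is a small set containing $M_0$. The first is the familiar observation that dp-rank bounds weight.

\begin{lemma}\label{lem:weight}
Suppose $P$ and $Q$ are generically stable over $M_0$, in any finite tuples of variables, and $(a,b)\models(P\otimes Q)|_A$. Then for any element $c\in\cU$, either $a\models P|_{Ac}$ or $b\models Q|_{Ac}$.
\end{lemma}
\begin{proof}
Extend $(a,b)$ to a realization of $(P^{(\omega)}\otimes Q^{(\omega)})|_A$. Since $P$ and $Q$ commute, the two Morley sequences are mutually indiscernible over $A$. One of them is therefore indiscernible over $Ac$. By generic stability, its terms realize the corresponding global type over $Ac$.
\end{proof}

For the rest of the section, fix $P$ as in Theorem \ref{thm:pairs}. Call a $k$-tuple \emph{generic over $A$} if it realizes $P^{(k)}|_A$. This does not depend on the order of the tuple.

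\begin{lemma}\label{lem:transfer}
Let $B\supseteq A$ be small. Suppose $a$ is an element generic over $A$, and $b$ is an element generic over $B$ but not over $Aa$. Then $a$ is generic over $B$.
\end{lemma}
\begin{proof}
Let $(b_i)_{i<\omega}$ be a Morley sequence in $P$ over $B$, and choose $a_i$ with $a_ib_i\equiv_B ab$. Fix $k\geq 1$. We show by induction on $j\leq k+1$ that $(a_0,\ldots,a_{j-1},b_j,\ldots,b_k)$ is generic over $A$. The case $j=0$ is clear. Assume the statement for $j\leq k$, and let $d$ list the $k$ entries other than $b_j$. Since $b_j$ is not generic over $Aa_j$, Lemma \ref{lem:weight} implies that $d$ is generic over $Aa_j$. As $a_j$ is generic over $A$, we obtain the statement for $j+1$.

Thus $(a_i)_{i<\omega}$ is a Morley sequence in $P$ over $A$. All of its terms realize $\tp(a/B)$, and so $\tp(a/B)=P|_B$.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thm:pairs}}}]
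Suppose not, and let $k\geq 2$ be maximal such that the first $k$ terms are generic over $M_0$. Move the first $k-2$ terms into the base. We obtain a set $A$ and an $A$-indiscernible sequence in which every pair is generic over $A$ and no triple is. Choose two $A$-conjugates $(b_i)_{i<\omega}$ and $(c_i)_{i<\omega}$ of this sequence such that $(b_0,b_1,c_0,c_1)$ is generic over $A$.

Suppose $(b_i,b_j)$ is generic over some $B\supseteq A$, and $l\notin\{i,j\}$. Then Lemma \ref{lem:transfer}, applied over $Ab_i$, shows that $(b_i,b_l)$ is generic over $B$. It follows that all pairs from $(b_i)_{i<\omega}$ are generic over $B$. The same holds for the other sequence. Therefore
\[
(b_i,b_j,c_s,c_t)\text{ is generic over $A$ whenever $i\neq j$ and $s\neq t$.}\tag{$\dagger$}
\]
By Ramsey's theorem and compactness, we may also assume that the two sequences are mutually indiscernible over $A$.

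Since $(b_2,c_2)\equiv_A(b_0,b_1)$, there is some $d$ with $(b_2,c_2,d)\equiv_A(b_0,b_1,b_2)$. So every pair from $b_2,c_2,d$ is generic over $A$, but the triple is not. By dp-minimality, one of $(b_i)_{i\geq 2}$ and $(c_i)_{i\geq 2}$ is indiscernible over $Ab_0b_1c_0c_1d$. By symmetry, assume it is the first.

By $(\dagger)$ and Lemma \ref{lem:weight}, one of $b_2,b_3$ is generic over $Ac_0c_1d$. Hence $b_2$ is, by indiscernibility. Also $c_2$ is generic over $Ad$, while $b_2$ is not generic over $Adc_2$. By Lemma \ref{lem:transfer} applied over $Ad$, it follows that $c_2$ is generic over $Ac_0c_1d$. So $(c_0,c_1,c_2)$ is generic over $A$, which is a contradiction.
\end{proof}

\section{From counting to generic stability}\label{sec:counting}

In this section and the next, we work in the setting of Subsection \ref{sec:coarse}. Given an $\cL$-formula $\varphi(x,y)$ with $|x|=1$, an element $a\in M^*$, and a hyperfinite set $N\seq(M^*)^y$, define the \textbf{trace}
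\[
\tr_\varphi(a/N)=\{b\in N:M^*\models\varphi(a,b)\}.
\]
This is an element of $V^*$, definable from $a$ and $N$.

\subsection{Bounding the number of traces}

We start with a finitary consequence of dp-minimality.

\begin{lemma}\label{lem:pattern}
Given $\cL$-formulas $\psi(x,z)$ and $\varphi(x,y)$ with $|x|=1$, there is some $k=k(\psi,\varphi)\geq 2$ for which the following configuration does not exist: distinct $\varphi$-types $\sigma_1,\ldots,\sigma_k$ over a common set, tuples $w_1,\ldots,w_k$, and elements $c_{ij}\models\sigma_j$ for $i,j\leq k$, such that $\psi(c_{ij},w_i)$ holds and $\psi(c_{ij},w_{i'})$ fails for all $i'>i$.
\end{lemma}
\begin{proof}
Suppose such configurations exist for all $k$. In one of them, choose a parameter $b_1$ on which the types disagree. Select a type $\tau_1$ from the smaller side, and repeat inside the larger side. This produces arbitrarily long sequences of parameters $b_t$ and types $\tau_t$ such that $\tau_l$ and $\tau_t$ disagree on $\varphi(x,b_t)$ for $t<l$. After discarding at most half of the indices, the truth value of $\varphi(x,b_t)$ in $\tau_t$ is constant. So for all $i<i'$ and $t<l$, the element in row $i$ realizing $\tau_l$ witnesses
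\[
\exists x\big(\psi(x,w_i)\wedge\neg\psi(x,w_{i'})\wedge(\varphi(x,b_t)\leftrightarrow\neg\varphi(x,b_l))\big).
\]
By Ramsey's theorem and compactness, there are mutually indiscernible sequences $(w_i)_{i<\omega}$ and $(b_t)_{t<\omega}$ with this property. Neither is indiscernible over a witness, contradicting dp-minimality.
\end{proof}

\begin{lemma}\label{lem:few}
Let $\psi$, $\varphi$, and $k$ be as in Lemma \ref{lem:pattern}. Fix a base $C$, a tuple $w\in(M^*)^z$ with $\delta(w/C)<\infty$, and $\gamma>0$. Let $Z$ be the set of $c\in M^*$ such that
\[
\delta\big(\tp^+(w/C)\cup\{\psi(c,z)\}\big)\leq\delta(w/C)-\gamma.
\]
If $N\seq (M^*)^y$ is $C$-definable and $\delta(N)<\gamma/k^2$, then the elements of $Z\cap\psi(M^*,w)$ have fewer than $k$ distinct $\varphi$-traces on $N$.
\end{lemma}
\begin{proof}
Note that $Z$ is invariant under $\equiv^+_C$. Suppose $c_1,\ldots,c_k\in Z\cap\psi(M^*,w)$ have distinct traces, and choose a tuple $e$ of at most $k^2$ members of $N$ distinguishing them. Then $\delta(e/C)<\gamma$, and so $\delta(w/Ce)>\delta(w/C)-\gamma$.

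Recursively choose $(w_i,c_{i1},\ldots,c_{ik})\equiv^+_{Ce}(w,c_1,\ldots,c_k)$ so that $w_i$ is independent over $Ce$ from everything chosen at earlier stages. If $i<i'$, then $\delta(w_{i'}/Cc_{ij})>\delta(w/C)-\gamma$. Since $c_{ij}\in Z$, this implies $\neg\psi(c_{ij},w_{i'})$. We have built the configuration forbidden by Lemma \ref{lem:pattern}.
\end{proof}

\subsection{Flat and sharp elements}

\begin{definition}
Let $a\in M^*$ have finite dimension over a base $C$.
\begin{enumerate}[$(1)$]
\item We call $a$ \textbf{flat} over $C$ if, for every $\cL$-formula $\varphi(x,y)$, there is some $\eta>0$ such that $\delta(\tr_\varphi(a/N)/C)=0$ for all $C$-definable $N$ with $\delta(N)<\eta$.
\item We call $a$ \textbf{sharp} over $C$ if, for every $\cL$-formula $\varphi(x,y)$, there are $\gamma>0$ and a $C$-definable hyperfinite set $X\seq M^*$ containing $a$ such that, for all $b\in(M^*)^y$, one of $X\cap\varphi(M^*,b)$ and $X\setminus\varphi(M^*,b)$ has dimension at most $\delta(a/C)-\gamma$.
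\end{enumerate}
\end{definition}

Sharpness is preserved when elements of dimension $0$ are added to the base. The packing lemma lets us pass from the first notion to the second.

\begin{lemma}\label{lem:flat}
If $a$ is flat over $C$, then $a$ is sharp over $CE$ for some countable set $E$ of elements of dimension $0$ over $C$.
\end{lemma}
\begin{proof}
Fix $\varphi(x,y)$. Let $\eta$ be given by flatness, and let $r$ be as in Fact \ref{fact:VC}$(b)$ for the instances of $\varphi$. Fix a rational $0<\beta<\eta/r$ and a $C$-definable set $X\seq M^*$ containing $a$ with $\delta(X)<\delta(a/C)+\beta/2$. By transfer and the Skolem functions, there is a $C$-definable set $N$ indexing a maximal $\mathbf{n}^{-\beta}$-separated family of instances, with respect to the normalized counting measure on $X$. Moreover, $\delta(N)\leq r\beta<\eta$. So $\tau_\varphi:=\tr_\varphi(a/N)$ has dimension $0$ over $C$.

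Let $X_\varphi$ be the set of elements of $X$ with trace $\tau_\varphi$. By maximality, each $\varphi(x,b)$ agrees on $X$ with some $\varphi(x,b')$, where $b'\in N$, outside a set of dimension at most $\delta(X)-\beta<\delta(a/C)-\beta/2$. Since $\varphi(x,b')$ is constant on $X_\varphi$, the set $X_\varphi$ witnesses sharpness for $\varphi$. Let $E$ consist of all the $\tau_\varphi$.
\end{proof}

\begin{lemma}\label{lem:sharp}
Suppose $a$ is sharp over $C$, and set $p=\tp^+(a/C)$. Then there is a global type $P$, generically stable over $M_C$, with the following properties.
\begin{enumerate}[$(i)$]
\item For every $\cL$-formula $\varphi(x,y)$, there is some $\gamma>0$ such that if $b\in(M^*)^y$ and $\varphi(x,b)\notin P$, then $\delta(p\cup\{\varphi(x,b)\})\leq\delta(p)-\gamma$.
\item If $b$ is a finite tuple from $M^*$, and $a'\models p$ is independent from $b$ over $C$, then $a'\models P|_{M_Cb}$. In particular, every realization of $p$ realizes $P|_{M_C}$.
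\end{enumerate}
\end{lemma}
\begin{proof}
Call an $\cL$-formula over $M^*$ \emph{wide} if adding it to $p$ does not lower the dimension. A realization of $p$ independent from $b$ satisfies only wide formulas over $M_Cb$, and such realizations exist by extension. By sharpness, a formula and its negation are never both wide. So the wide formulas form a complete type over $M^*$ satisfying $(i)$ and $(ii)$.

Fix $\varphi(x,y)$ and let $X$ witness sharpness. Since $\delta(X)\geq\delta(p)$, the proportion of $X$ satisfying $\varphi(x,b)$ is infinitesimally close to $1$ if this formula is wide, and infinitesimal otherwise. By Fact \ref{fact:VC}$(a)$, transfer, and the Skolem functions, there are $a_1,\ldots,a_s\in M_C$ such that $\varphi(x,b)$ is wide exactly when it holds of a majority of the $a_i$. Since $M^*\prec\cU$, these majority conditions define a global type $P$. It is definable over $M_C$ and finitely satisfiable in $M_C$, so Fact \ref{fact:gs}$(a)$ applies.
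\end{proof}

\subsection{Definable paths}

The next result says that dependence witnessed uniformly by an $\cL$-formula survives along a path of any finite length.

\begin{proposition}\label{prop:path}
Let $\theta(x,x')$ be a symmetric $\cL$-formula over $M_C$, with $|x|=|x'|=1$. Suppose $\ell\geq 1$, and $u_0,\ldots,u_\ell\in M^*$ have finite dimension over $C$ and satisfy $\theta(u_j,u_{j+1})$ for $j<\ell$. Assume there is some $\gamma>0$ such that, for all $j\leq \ell$ and all $c\in M^*$,
\[
\delta\big(\tp^+(u_j/C)\cup\{\theta(x,c)\}\big)\leq\delta(u_j/C)-\gamma.\tag{$\ast$}
\]
Then $I(u_0;u_\ell/C)>0$.
\end{proposition}
\beg\begin{proof}
Suppose $I(u_0;u_\ell/C)=0$. We first show that traces can be passed between neighbors.\medskip

\noindent\emph{Claim.} Fix $i,j$ with $|i-j|=1$, and an $\cL$-formula $\varphi(x,y)$. There are an $\cL$-formula $\varphi'(x,y')$, an integer $k$, and $\eta>0$ with the following property. For any nonempty $C$-definable $N$ with $\delta(N)<\eta$, there is a nonempty $C$-definable $N'$ such that $\delta(N')\leq k\delta(N)$ and $\tr_\varphi(u_j/N)$ is algebraic over $C\cup\{\tr_{\varphi'}(u_i/N')\}$.

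\noindent\emph{Proof.} Let $\cF$ be the set of $\varphi$-traces on $N$ of elements of $\theta(M^*,u_i)$. Apply Lemma \ref{lem:few}, with $w$ consisting of $u_i$ and the parameters of $\theta$. By $(\ast)$, we have $Z=M^*$. So we obtain $k$ and $\eta$ such that $|\cF|<k$ whenever $\delta(N)<\eta$.

Consider the $2^k$ formulas
\[
\exists x'\Big(\theta(x',x)\wedge\bigwedge_{t\leq k}\varphi(x',y_t)^{s_t}\Big),\qquad s\in\{0,1\}^k.
\]
Code them into a single formula $\varphi'$ using two distinct elements of $M_C$. Let $N'$ be the product of $N^k$ with the finite set of parameter tuples needed for this coding and for $\theta$.

A hyperfinite set $\sigma\seq N$ belongs to $\cF$ if and only if, on any $k$ points of $N$, it agrees with some member of $\cF$. Indeed, if $\sigma\notin\cF$, we can choose one point of disagreement for each member. Hence the finite set $\cF$ is definable over $C\cup\{\tr_{\varphi'}(u_i/N')\}$. It contains $\tr_\varphi(u_j/N)$.\hfill$\square_{\text{claim}}$\medskip

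Fix $j$ and $\varphi$, and iterate the claim toward both ends of the path. We see that if $N$ is $C$-definable and $\delta(N)$ is small enough, then $\tau=\tr_\varphi(u_j/N)$ is algebraic over both $Cu_0$ and $Cu_\ell$. Therefore
\[
\delta(\tau/C)=I(\tau;u_0/C)\leq I(u_\ell;u_0/C)=0.
\]
So each $u_j$ is flat over $C$. By Lemma \ref{lem:flat}, after adding elements of dimension $0$ to $C$, we may assume each $u_j$ is sharp over $C$. Let $P_j$ be the type given by Lemma \ref{lem:sharp}. By $(\ast)$, the formula $\theta(x,c)$ fails for any realization of $\tp^+(u_j/C)$ independent from $c$. Thus $\theta(x,c)\notin P_j$ for all $j$ and all $c\in M^*$.

We show by induction that $u_0\not\models P_0|_{M_Cu_j}$ for $1\leq j\leq\ell$. For $j=1$, this is witnessed by $\theta$. Suppose it holds for $j<\ell$. We also have $u_{j+1}\not\models P_{j+1}|_{M_Cu_j}$, again by $\theta$. So Lemma \ref{lem:weight}, with $c=u_j$, gives $(u_0,u_{j+1})\not\models(P_0\otimes P_{j+1})|_{M_C}$. Since $u_{j+1}\models P_{j+1}|_{M_C}$, the statement holds for $j+1$.

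The case $j=\ell$ contradicts Lemma \ref{lem:sharp}$(ii)$.
\end{proof}

\section{Expanding tuples}\label{sec:expanding}

In this section, $\bbar=(b_1,\ldots,b_r)$ is a tuple from $V^*$ of finite dimension over a base $C$. Each entry $b_i$ may itself be a finite tuple. We write $b_{\neq i}$ for the result of deleting $b_i$.

\subsection{Existence and basic properties}

\begin{definition}
The tuple $\bbar$ is \textbf{expanding} over $C$ if there is some $0\leq\rho<1$ such that, for every countable set $E$,
\[
\min_{i\leq r} I(b_{\neq i};E/C)\leq\rho\, I(\bbar;E/C).
\]
\end{definition}

By saturation, this depends only on $\tp^+(\bbar/C)$. For $r=2$, one should think of a random edge in a sparse expander graph.

\begin{lemma}\label{lem:exist}
Suppose $\delta(b_i/Cb_{\neq i})>0$ for all $i$. Then there is a base $D\supseteq C$ such that $\bbar$ is expanding over $D$ and $\delta(b_i/Db_{\neq i})>0$ for all $i$.
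\end{lemma}
\begin{proof}
Choose $0<\lambda<1$ with $\lambda\delta(\bbar/C)<\min_i\delta(b_i/Cb_{\neq i})$. For a base $D\supseteq C$, set
\[
\Phi(D)=\sum_{i\leq r}\delta(b_i/Db_{\neq i})-\lambda\delta(\bbar/D)=(r-\lambda)\delta(\bbar/D)-\sum_{i\leq r}\delta(b_{\neq i}/D).
\]
This function is bounded, and it is continuous along countable increasing unions. Let $C_0=C$. Given $C_t$, choose $C_{t+1}\supseteq C_t$ so that $\Phi(C_{t+1})$ is at least $\Phi(C_t)$ and is within $2^{-t}$ of the supremum of $\Phi$ on bases containing $C_t$. Let $D=\bigcup_tC_t$. Then $\Phi(D)\geq\Phi(C)$, and $\Phi(DE)\leq\Phi(D)$ for all countable $E$.

The second inequality says that $\sum_i I(b_{\neq i};E/D)\leq(r-\lambda)I(\bbar;E/D)$. So $\bbar$ is expanding over $D$, with $\rho=1-\lambda/r$. The first gives
\[
\sum_{i\leq r}\big(\delta(b_i/Cb_{\neq i})-\delta(b_i/Db_{\neq i})\big)\leq\lambda\delta(\bbar/C).
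\]
The summands are nonnegative, and so $\delta(b_i/Db_{\neq i})>0$ by the choice of $\lambda$.
\end{proof}

\begin{lemma}\label{lem:inherit}
Suppose $\bbar$ is expanding over $C$.
\begin{enumerate}[$(a)$]
\item If $I(\bbar;F/C)=0$ for a countable set $F$, then $\bbar$ is expanding over $CF$.
\item Every nonempty subtuple $b_J=(b_j)_{j\in J}$ is expanding over $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $(a)$. For any subtuple $v$ of $\bbar$, we have $I(v;E/CF)=I(v;EF/C)$.

Part $(b)$. Fix $E$, and assume without loss of generality that $I(b_J;E/C)>0$. After replacing $\bbar$ by a conjugate over $Cb_J$, we may assume $I(\bbar;E/Cb_J)=0$. Then there is some $i$ such that
\[
I(b_{J\setminus\{i\}};E/C)\leq I(b_{\neq i};E/C)\leq\rho\, I(\bbar;E/C)=\rho\, I(b_J;E/C).
\]
Since $\rho<1$, we must have $i\in J$.
\end{proof}

\subsection{Elements linked with an expanding tuple}

\begin{definition}
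Let $v$ have finite dimension over $C$. An element $a\in M^*$ is \textbf{linked} with $v$ over $C$ if there are an $\cL$-formula $\psi(x,z)$ and a tuple $w$ from $M^*\cap\dcl(Cv)$ such that $\psi(a,w)$ holds and
\[
\delta\big(\tp^+(w/C)\cup\{\psi(a,z)\}\big)<\delta(w/C).
\]
\end{definition}

In other words, $a$ depends on $v$, and a formula of $T$ detects this. We now come to the central step of the paper.

\begin{theorem}\label{thm:unlinked}
Suppose $\bbar$ is expanding over $C$, and $a\in M^*\cap\dcl(C\bbar)$. Then there is some $i$ such that $a$ is not linked with $b_{\neq i}$ over $C$.
\end{theorem}
\begin{proof}
Toward a contradiction, suppose $a$ is linked with each $b_{\neq i}$, witnessed by $\psi_i$ and $w_i$. Write $a=f(\bbar)$, where $f$ is a $C$-definable function.\medskip

\noindent\emph{Claim 1.} The element $a$ is flat over $C$.

\noindent\emph{Proof.} Fix $\varphi(x,y)$. If $\gamma$ is small enough, then the set $Z$ of Lemma \ref{lem:few}, formed using $\psi_i$ and $w_i$, contains all realizations of $\tp^+(a/C)$. So if $N$ is $C$-definable and $\delta(N)$ is small enough, then $\tau=\tr_\varphi(a/N)$ has finitely many conjugates over $Cw_i$, for each $i$. Hence
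\[
I(b_{\neq i};\tau/C)=\delta(\tau/C)=I(\bbar;\tau/C)
\]
for all $i$. Expansion forces $\delta(\tau/C)=0$.\hfill$\square_{\text{claim}}$\medskip

Our assumptions are preserved when elements of dimension $0$ are added to $C$. So by Lemma \ref{lem:flat}, we may assume $a$ is sharp over $C$. Set $p=\tp^+(a/C)$, and let $P$ be as in Lemma \ref{lem:sharp}.

For each $i\leq r$, apply Lemma \ref{lem:indisc} to $\bbar$ over $Cb_{\neq i}$. This gives a sequence $(\bbar^{i}_k)_{k<\omega}$ of tuples that agree with $\bbar$ outside entry $i$. Set $a^i_k=f(\bbar^i_k)$.\medskip

\noindent\emph{Claim 2.} There are $\gamma>0$ and a symmetric $\cL$-formula $\theta(x,x')$ over $M_C$ such that $\theta(a^i_0,a^i_1)$ holds for all $i$, and $\delta(p\cup\{\theta(x,c)\})\leq\delta(p)-\gamma$ for all $c\in M^*$.

\noindent\emph{Proof.} By the definition of linked elements, a realization of $p$ that is independent from $w_i$ cannot satisfy $\psi_i(x,w_i)$. So $\psi_i(x,w_i)\notin P$. But every $a^i_k$ satisfies this formula. Thus the $M_C$-indiscernible sequence $(a^i_k)_{k<\omega}$ is not a Morley sequence in $P$. By Theorem \ref{thm:pairs}, $(a^i_0,a^i_1)\not\models P^{(2)}|_{M_C}$.

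Since $P^{(2)}$ is symmetric, a finite disjunction gives a symmetric formula $\theta_0(x,x')\notin P^{(2)}$ over $M_C$ that holds of all $r$ pairs. Let $\chi(x')$ be a formula over $M_C$ defining $\{c:\theta_0(x,c)\notin P\}$. Then $\chi\in P$. Set
\[
\theta(x,x'):=\theta_0(x,x')\wedge\chi(x)\wedge\chi(x').
\]
This formula still holds of the $r$ pairs, and $\theta(x,c)\notin P$ for every $c$. Now apply Lemma \ref{lem:sharp}$(i)$.\hfill$\square_{\text{claim}}$\medskip

By a \emph{path}, we mean a finite sequence of realizations of $p$ in which consecutive terms satisfy $\theta$.\medskip

\noindent\emph{Claim 3.} There is a path $a_0,\ldots,a_\ell$, with $\ell\geq 1$, such that $I(a_0;a_\ell/C)<\gamma/4$.

\noindent\emph{Proof.} We construct realizations $s_0,s_1,\ldots$ of $\tp^+(\bbar/C)$, starting with $s_0=\bbar$. Given $s_k$, use expansion to choose $i$ so that $v=(s_k)_{\neq i}$ satisfies $I(v;s_0/C)\leq\rho\, I(s_k;s_0/C)$. Then choose $s_{k+1}$ so that
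\[
(s_k,s_{k+1})\equiv^+_C(\bbar^i_0,\bbar^i_1)\quad\text{and}\quad I(s_{k+1};s_0/Cs_k)=0.
\]
The tuple $v$ is also a subtuple of $s_{k+1}$, and
\[
\delta(s_{k+1}/Cs_ks_0)=\delta(s_{k+1}/Cs_k)=\delta(s_{k+1}/Cv).
\]
Therefore $I(s_{k+1};s_0/Cv)=0$, and so
\[
I(s_{k+1};s_0/C)=I(v;s_0/C)\leq\rho\, I(s_k;s_0/C).
\]
The elements $a_k=f(s_k)$ form a path, and $I(a_0;a_\ell/C)\leq\rho^\ell\delta(\bbar/C)$. Take $\ell$ large.\hfill$\square_{\text{claim}}$\medskip

Finally, we make the endpoints exactly independent, at a small cost in dimension. Let $e=a_\ell$, and choose $a_0'\equiv^+_{Ce}a_0$ independent from $a_0$ over $Ce$. There is a path of length $2\ell$ from $a_0$ through $e$ to $a'_0$. Let $\bar{u}=(u_0,\ldots,u_{2\ell})$ be a conjugate of this path over $Ca_0a_0'$ that is independent from $e$ over $Ca_0a_0'$. Then
\[
I(\bar{u};e/C)=I(a_0a_0';e/C)\leq 2\delta(a_0/C)-2\delta(a_0/Ce)<\gamma/2.
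\]
So $\delta(u_j/Ce)>\delta(p)-\gamma/2$ for all $j$. By Claim 2, for all $j$ and all $c\in M^*$,
\[
\delta\big(\tp^+(u_j/Ce)\cup\{\theta(x,c)\}\big)\leq\delta(p)-\gamma<\delta(u_j/Ce)-\gamma/2.
\]
But $u_0=a_0$ and $u_{2\ell}=a_0'$ are independent over $Ce$. This contradicts Proposition \ref{prop:path}.
\end{proof}

\subsection{Intersections of thin sets}

\begin{definition}
Let $b$ have finite dimension over $C$. A set $X\seq(M^*)^m$ is \textbf{$b$-thin over $C$} if it is defined by $\psi(x,g(b))$, where $\psi$ is an $\cL$-formula and $g$ is a $C$-definable function such that, for every $c\in(M^*)^m$,
\[
\delta\big(\tp^+(b/C)\cup\{\psi(c,g(y))\}\big)<\delta(b/C).
\]
\end{definition}

\begin{theorem}\label{thm:thin}
Suppose $(b_1,\ldots,b_r)$ is expanding over $C$, and $X_j\seq(M^*)^m$ is $b_j$-thin over $C$ for each $j$. If $r>m$, then $X_1\cap\ldots\cap X_r=\emptyset$.
\end{theorem}
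\begin{proof}
Let $\psi_j(x,g_j(b_j))$ witness that $X_j$ is thin. We use induction on $m$. If $m=0$, then thinness implies $\psi_1(g_1(y))\notin\tp^+(b_1/C)$, and so $X_1=\emptyset$.

Suppose $m\geq 1$ and the intersection is nonempty. By the Skolem functions, it has a point in $\dcl(C\bbar)$. Let $a$ be the first coordinate of this point. By Theorem \ref{thm:unlinked}, we may assume $a$ is not linked with $v=(b_1,\ldots,b_{r-1})$ over $C$. The tuple $w=(g_j(b_j))_{j<r}$ satisfies
\[
\exists x_2\ldots x_m\bigwedge_{j<r}\psi_j(a,x_2,\ldots,x_m,z_j).
\]
Since $a$ is not linked with $v$, this formula is also satisfied by some $w'\equiv^+_Cw$ with $\delta(w'/Ca)=\delta(w/C)$. Choose $v'=(b_1',\ldots,b'_{r-1})$ so that $v'w'\equiv^+_Cvw$ and $v'$ is independent from $a$ over $Cw'$. Then $I(v';a/C)=0$.

By Lemma \ref{lem:inherit}, $v'$ is expanding over $Ca$. For $j<r$, let $X'_j\seq(M^*)^{m-1}$ be defined by $\psi_j(a,x_2,\ldots,x_m,g_j(b'_j))$. Since $\delta(b'_j/Ca)=\delta(b_j/C)$, this set is $b'_j$-thin over $Ca$. These $r-1$ sets have a common point, contradicting the induction hypothesis.
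\end{proof}

\section{VC-density and packing numbers}\label{sec:density}

\subsection{Counting types}

It remains to extract thin sets from a formula with too many types. We use two elementary lemmas. The first is a form of order shattering \cite{ARS}, and is proved by the induction used for Pajor's version of the Sauer-Shelah Lemma.

\begin{definition}
Let $B$ be a finite linear order, and fix $\cF\seq 2^B$. A set $S\seq B$ is \textbf{adaptively shattered} by $\cF$ if, for any functions $h_b\colon 2^{B_{<b}}\to 2$ indexed by $b\in S$, there is some $\sigma\in\cF$ with $\sigma(b)=h_b(\sigma|_{B_{<b}})$ for all $b\in S$.
\end{definition}

Such sets are shattered in the usual sense, and the property passes to subsets.

\begin{lemma}\label{lem:shatter}
At least $|\cF|$ subsets of $B$ are adaptively shattered by $\cF$.
\end{lemma}
\begin{proof}
Use induction on $|B|$, the case $B=\emptyset$ being trivial. Let $b_0=\min B$. For $t\in\{0,1\}$, let $\cF_t$ consist of the restrictions to $B\setminus\{b_0\}$ of those $\sigma\in\cF$ with $\sigma(b_0)=t$. Let $\cS_t$ be the collection of sets adaptively shattered by $\cF_t$. Then $\cF$ adaptively shatters each $S\in\cS_0\cup\cS_1$, and also $S\cup\{b_0\}$ for each $S\in\cS_0\cap\cS_1$. This gives $|\cS_0|+|\cS_1|\geq|\cF|$ sets.
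\end{proof}

\begin{lemma}\label{lem:partner}
Suppose $\varphi(x,y)$ is NIP. There are $K$ and $0<\alpha<1$ with the following property. For any nonempty finite linearly ordered set $U\seq\cU^y$, there is a function $g\colon U\setminus\{\min U\}\to U$ such that $g(b)<b$ for all $b$ and, for all $c\in\cU^x$,
\[
|\{b:\cU\models\varphi(c,b)\leftrightarrow\neg\varphi(c,g(b))\}|\leq K|U|^\alpha.
\]
\end{lemma}
\begin{proof}
Apply Fact \ref{fact:VC}$(c)$ to the sets $\varphi(c,\cU)$. In each pair, map the larger element to the smaller and delete the larger. Repeat with the remaining elements until only $\min U$ is left. Each round retains at most two thirds of the elements, so the bounds from the rounds are dominated by a geometric series.
\end{proof}

\begin{theorem}\label{thm:density}
If $T$ is dp-minimal and $\varphi(x,y)$ is a formula with $|x|=m$, then $\pi_\varphi(n)=O(n^{m+\epsilon})$ for every $\epsilon>0$.
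\end{theorem}
\begin{proof}
After passing to a reduct, we may assume $\cL$ is countable. Suppose the bound fails for some $\epsilon>0$, and fix $M\models T$. Then there are finite sets $B_k\seq M^y$ such that $|B_k|\to\infty$ and there are at least $|B_k|^{m+\epsilon}$ $\varphi$-types over $B_k$. Order each $B_k$ linearly. Form $V^*$ as in Subsection \ref{sec:coarse}, and let $(B,<)$ be the ultraproduct of these ordered sets. Set $\mathbf{n}=|B|$ and $C_0=\{\mathbf{n},B,<\}$.

Let $\cF$ be the hyperfinite family of $\varphi$-types over $B$ realized in $M^*$. By Lemma \ref{lem:shatter} and transfer, the sets adaptively shattered by $\cF$ form a $C_0$-definable family of dimension at least $m+\epsilon$. Since $\varphi$ is NIP, their sizes have a standard bound. So one of these sets is enumerated by a finite tuple of dimension greater than $m$ over $C_0$. Let $\bbar=(b_1,\ldots,b_r)$ be a minimal subtuple of the same dimension. Then $\delta(b_i/C_0b_{\neq i})>0$ for all $i$. Also $r>m$, since each entry has dimension at most $1$.

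By Lemma \ref{lem:exist}, there is a base $C\supseteq C_0$ over which $\bbar$ is expanding and every $b_j$ has positive dimension. Let $\alpha$ be as in Lemma \ref{lem:partner}. For each $j$, choose a $C$-definable set $U_j\seq B$ containing $b_j$, with $\alpha\delta(U_j)<\delta(b_j/C)$. Note that $b_j\neq\min U_j$. By transfer and the Skolem functions, there is a $C$-definable function $g_j$ satisfying Lemma \ref{lem:partner} for $U_j$. Hence
\[
X_j=\{c\in(M^*)^m:M^*\models\varphi(c,b_j)\leftrightarrow\neg\varphi(c,g_j(b_j))\}
\]
is $b_j$-thin over $C$.

Finally, $\{b_1,\ldots,b_r\}$ is adaptively shattered by $\cF$, and $g_j(b_j)<b_j$. Using the functions $h_{b_j}(\sigma)=1-\sigma(g_j(b_j))$, we obtain a point in $X_1\cap\ldots\cap X_r$. This contradicts Theorem \ref{thm:thin}.
\end{proof}

\subsection{Characterizing dp-minimality}

\begin{proof}[\textnormal{\textbf{Proof of the Main Theorem}}]
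$(i)\Rightarrow(ii)$. This is Theorem \ref{thm:density}.

$(ii)\Rightarrow(iii)$. This is trivial.

$(ii)\Rightarrow(iv)$. Apply $(ii)$ to $\varphi$ with the roles of $x$ and $y$ exchanged. We see that the instances $\varphi(x,b)$ cut out $O(n^{|y|+\eta})$ subsets from any $n$-element set. Now use Fact \ref{fact:VC}$(b)$.

$(iii)\Rightarrow(i)$ and $(iv)\Rightarrow(i)$. Suppose $T$ is not dp-minimal. Code the two formulas of an ict-pattern into a single formula $\varphi(x,y)$, where $y$ is the single variable of the pattern. Then for each $t$, there is a set $A\seq\cU^x$ of size $2t$ from which the instances $\varphi(x,b)$ cut out $t^2$ distinct two-element subsets. So $\vc^T(1)\geq 2$. Moreover, if $\mu$ is the uniform measure on $A$, then $\#(\varphi,\mu,1/t)\geq t^2$. Thus both $(iii)$ and $(iv)$ fail.
\end{proof}

VC-minimal theories and the fields $\mathbb{Q}_p$ are dp-minimal \cite{DGL}. We therefore obtain the optimal bound in the two cases discussed in the introduction.

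\begin{corollary}
If $T$ is VC-minimal, or is the theory of $\mathbb{Q}_p$, then $\vc^T(m)=m$ for all $m$.
\end{corollary}

Matou\v{s}ek \cite{MatFH} proved that a set system with dual shatter function $o(n^k)$ has fractional Helly number at most $k$. Since Theorem \ref{thm:density} gives $\pi_\varphi(n)=o(n^{m+1})$, definable families in $m$ variables satisfy the same bound as convex sets in $\R^m$.

\begin{corollary}
Assume $T$ is dp-minimal, and fix $\varphi(x,y)$ with $|x|=m$. For every $\alpha>0$, there is some $\beta>0$ with the following property. Given $n>m$ instances of $\varphi$, if at least $\alpha\binom{n}{m+1}$ of the subfamilies of size $m+1$ are consistent, then some subfamily of size at least $\beta n$ is consistent.
\end{corollary}

\begin{remark}
The $\epsilon$ in Theorem \ref{thm:density} cannot be removed. For $k\geq 3$, let $G_k$ be a finite $k$-regular graph of girth greater than $k$. Subdivide each edge once, and take the disjoint union over all $k$. The resulting graph is nowhere dense, hence monadically stable \cite{AA}, and hence dp-minimal \cite{BL}. But the edge relation has at least $kn/2$ types over the $n$ original vertices of $G_k$.
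\end{remark}

Our argument uses dp-rank one in Theorem \ref{thm:pairs} and throughout Section \ref{sec:counting}, and we have not been able to extend it to higher rank. So we leave the following part of the problem open.

\begin{question}\label{ques:rank}
If the dp-rank of $x=x$ is $d<\omega$, must $\pi_\varphi(n)\leq n^{d+o(1)}$ for every formula $\varphi(x,y)$?
\end{question}

The proof of Theorem \ref{thm:density} shows that it would suffice to prove Theorem \ref{thm:thin} with $m$ replaced by the dp-rank of the ambient set.

\begin{thebibliography}{99}

\bibitem{AA} H. Adler and I. Adler, \emph{Interpreting nowhere dense graph classes as a classical notion of model theory}, European J. Combin. 36 (2014).

\bibitem{ARS} R. P. Anstee, L. R\'onyai, and A. Sali, \emph{Shattering news}, Graphs Combin. 18 (2002).

\bibitem{ADHMS} M. Aschenbrenner, A. Dolich, D. Haskell, D. Macpherson, and S. Starchenko, \emph{Vapnik-Chervonenkis density in some theories without the independence property, I}, Trans. Amer. Math. Soc. 368 (2016).

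\bibitem{BP} S. Basu and D. Patel, \emph{VC density of definable families over valued fields}, J. Eur. Math. Soc. 23 (2021).

\bibitem{BB} M. Bays and E. Breuillard, \emph{Projective geometries arising from Elekes-Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{BL} S. Braunfeld and M. C. Laskowski, \emph{Characterizations of monadic NIP}, Trans. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem{CMT} P. Caputo, G. Menz, and P. Tetali, \emph{Approximate tensorization of entropy at high temperature}, Ann. Fac. Sci. Toulouse Math. 24 (2015).

\bibitem{CW} B. Chazelle and E. Welzl, \emph{Quasi-optimal range searching in spaces of finite VC-dimension}, Discrete Comput. Geom. 4 (1989).

\bibitem{CGH} G. Conant, K. Gannon, and J. E. Hanson, \emph{Generic stability, randomizations, and NIP formulas}, arXiv:2308.01801.

\bibitem{CGH2} G. Conant, K. Gannon, and J. E. Hanson, \emph{Generically stable Keisler measures}, arXiv:2608.24605.

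\bibitem{DGL} A. Dolich, J. Goodrick, and D. Lippel, \emph{Dp-minimality: basic facts and examples}, Notre Dame J. Form. Log. 52 (2011).

\bibitem{DEMMPT} J. Dreier, I. Eleftheriadis, N. M\"ahlmann, R. McCarty, M. Pilipczuk, and S. Toru\'nczyk, \emph{First-order model checking on monadically stable graph classes}, FOCS 2024.

\bibitem{FS} J. Fox and B. Sudakov, \emph{Dependent random choice}, Random Structures Algorithms 38 (2011).

\bibitem{Gui} V. Guingona, \emph{On VC-density in VC-minimal theories}, Notre Dame J. Form. Log. 63 (2022).

\bibitem{GH} V. Guingona and C. D. Hill, \emph{On Vapnik-Chervonenkis density over indiscernible sequences}, Math. Log. Q. 60 (2014).

\bibitem{Hau} D. Haussler, \emph{Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik-Chervonenkis dimension}, J. Combin. Theory Ser. A 69 (1995).

\bibitem{Hru} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013).

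\bibitem{HP} E. Hrushovski and A. Pillay, \emph{On NIP and invariant measures}, J. Eur. Math. Soc. 13 (2011).

\bibitem{KOU} I. Kaplan, A. Onshuus, and A. Usvyatsov, \emph{Additivity of the dp-rank}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{Mat} J. Matou\v{s}ek, \emph{Geometric Discrepancy}, Springer, 1999.

\bibitem{MatFH} J. Matou\v{s}ek, \emph{Bounded VC-dimension implies a fractional Helly theorem}, Discrete Comput. Geom. 31 (2004).

\bibitem{PST} M. Pilipczuk, S. Siebertz, and S. Toru\'nczyk, \emph{On the number of types in sparse graphs}, LICS 2018.

\bibitem{Sim} P. Simon, \emph{A Guide to NIP Theories}, Lecture Notes in Logic 44, Cambridge University Press, 2015.

\bibitem{Tom} I. Tomon, \emph{Robust (rainbow) subdivisions and simplicial cycles}, Adv. Comb. (2024).

\end{thebibliography}

\end{document}
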